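\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\chr}{char}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{Bend and break holds for curves with varying moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mori's bend-and-break lemma produces a rational curve through a point $x$ from
a family of maps through $x$ with fixed domain. We let the domain vary, and prove
that every family of maps from genus $g$ curves through $x$ with at least $2g-1$
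moduli breaks off a rational curve through $x$. The bound is optimal, and it holds
at every point of every projective variety in every characteristic. As a
consequence, over an uncountable algebraically closed field of any characteristic,
threefolds containing all curves are rationally chain connected. In positive
characteristic they can be of general type.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $k$ is an algebraically closed field of any characteristic.

Rational curves on a variety are usually found by starting with curves of higher
genus that move. There are two standard methods. The first is Mori's
bend-and-break lemma \cite{Mo}: a nonconstant family of maps $(C,o)\to(X,x)$ from
a \emph{fixed} pointed curve of positive genus breaks off a rational curve through
$x$. The recent refinements of Jovinelly, Lehmann and Riedl \cite{JLR25,JLR26}
also start from a fixed curve. If the domain varies, a dimension count reduces to
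Mori's lemma only for families with more than $\dim M_{g,1}=3g-2$ parameters. This
says nothing about a variety that contains each curve of genus $g$ just once.

The second method bounds the number of sections of a normal sheaf. Lou \cite{Lou}
used it to show that, in characteristic zero, a smooth projective $n$-fold with
$n\geq2$ is uniruled if it is covered by curves of geometric genus $g\geq 2$ whose
\emph{variation}, the dimension of their image in $M_g$, exceeds $n+g-2$. He
deduced that a smooth projective threefold containing a general curve of genus
$g>21$ is rationally connected, a converse to a theorem of Sankaran \cite{Sa}.
Chen, Lazarsfeld and Moretti \cite{CLM} bound the genus of curves through many
general points in a similar way. This method rests on generic smoothness, so it is
confined to characteristic zero and to general points of the locus that the curves
sweep out.

Our main result is the optimal form of Mori's lemma for a varying domain. The
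\emph{number of moduli} of a family of maps is the dimension of its image in the
space of stable maps.

\begin{thm}[Theorem \ref{break}]\label{intro-break}
Let $X$ be a projective variety, let $x\in X$, and let $g\geq1$. If an irreducible
family of nonconstant maps $(C,o)\to(X,x)$ from smooth pointed curves of genus $g$
has at least $2g-1$ moduli, then it specializes to a stable map having a rational
component whose image is a curve through $x$.
\end{thm}

The covers of a fixed elliptic curve have $2g-2$ moduli, so the bound is sharp for
every $g$. It does not depend on the dimension of $X$ or on the degree of the maps.
The point $x$ may be special or singular, and the maps may be multiple covers or
inseparable. To our knowledge the theorem is new in characteristic zero as well.

The rational curve is a component of a limit of the given curves. This lets us
lift rational curves from the base of a fibration without the Graber--Harris--Starr
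theorem. We need this because, in characteristic $p$, the base of the maximal
rationally chain connected (MRCC) fibration can itself be uniruled \cite{Go}.

\begin{thm}[Theorem \ref{mrcc}]
Assume $k$ is uncountable. Let $X$ be a normal projective variety with MRCC
fibration $\rho:X\dashrightarrow Y$. If a covering family of nonconstant maps from
smooth curves of genus $g\geq2$ has variation $\nu\geq 2g-2+\dim Y$, then $\rho$
contracts its general member. In particular, $X$ is uniruled if
$\nu\geq 2g-2+\dim X$.
\end{thm}

For birational maps in characteristic zero, Lou's uniruledness bound is smaller.
Ours is still enough to treat varieties containing all curves, now in every
characteristic.

\begin{thm}[Theorem \ref{allcurves}]
Assume $k$ is uncountable. Let $X$ be a projective variety of dimension $n\geq3$
into which a very general curve of genus $g$ embeds.
\begin{enumerate}
\item If $n=3$ and $g\geq7$, then $X$ is rationally chain connected.
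\item If $g\geq\max(n+1,10)$, then $X$ contains a rationally chain connected
subvariety of dimension at least $3$.
\end{enumerate}
In characteristic zero the word ``chain'' can be omitted.
\end{thm}

The genus $7$ is optimal. In positive characteristic we do not know whether
``chain'' can be omitted, and we claim no converse. The next result shows that in
that case the theorem cannot be proved by making the canonical class negative on
the curves, as is done in \cite{Lou}.

\begin{thm}[Theorem \ref{example}]
If $\chr k\geq5$, there is a smooth projective threefold of general type into which
every smooth projective curve embeds.
\end{thm}

We prove Theorem \ref{intro-break} by induction on $g$. The difficulty is that
when the curves degenerate, nearly all of their moduli may pass to components that
are contracted or that miss $x$. We therefore use a contraction of the parameter
space that forgets such components. It exists in characteristic $p$ by a theorem of
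Keel \cite{Ke}, so, like Mori, we reach characteristic zero by reduction modulo $p$.
The key step is Theorem \ref{purity}: after the contraction, the singular curves
have codimension at most the amount of genus that has been forgotten. This is a
local analogue of Diaz's bound for complete subvarieties of $M_g$. The idea of
imposing more and more ramification on an auxiliary pencil comes from the proofs of
that bound by Diaz \cite{Di} and Looijenga \cite{Loo}.

\section{Proofs}

Varieties are integral. A component of a nodal curve is \emph{rational} if its
normalization is $\PP^1$. The stack of stable maps of given genus and degree to a
projective space is proper over $\mathbb Z$, with finite diagonal and projective
coarse space \cite{AO}. By \cite[Theorem 2.7]{EHKV}, every closed subvariety of the
coarse space has a finite cover that carries a family.

To \emph{split} a family of stable curves or maps over a variety $B$ is to replace
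$B$ by a finite cover over which the family is obtained by gluing, along sections,
pointed families with smooth connected general fibers. We call these families the
\emph{constituents}. Splitting is always possible, because gluing morphisms are
finite.

Let $\psi_i$ be the cotangent line at the $i$th marked point. We use two known
results.
\begin{itemize}
\item (Keel \cite[Theorem 0.4]{Ke}.) In positive characteristic, $\psi_i$ is
semiample on $\Mbar_{g,m}$. It has positive degree on every complete irreducible
curve that meets the locus of smooth curves.
\item (Diaz \cite{Di}; see \cite[p.~412]{Loo} for positive characteristic.) For
$g\geq2$, a complete subvariety of $M_g$ has dimension at most $g-2$. Since
$M_{1,1}$ is affine, a complete subvariety of $M_{g,1}$ has dimension at most $g-1$
for every $g\geq1$.
\end{itemize}

Let $C$ be a stable curve of genus $g$ with marked points $q_1,\dots,q_m$ and
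possibly others. A component is \emph{visible} if it contains some $q_i$. The
\emph{visible curve} $V$ is the normalization of the union of the visible
components. Its \emph{special points} are the preimages of the nodes of $C$. Their
complement $V^\circ$ is an open subset of both $V$ and $C$. Isomorphisms of visible
curves are required to preserve all marked points lying on them and the set of
special points. We put
\[
\psi=\psi_1+\dots+\psi_m,\qquad \delta(C)=g-1+\chi(\cO_V).
\]

\begin{lem}\label{visible}
Let $\chr k>0$, and consider a family of such curves over a connected projective
scheme $B$.
\begin{enumerate}
\item If $\psi$ is numerically trivial on $B$, then all fibers have isomorphic
visible curves.
\item If $B$ is an irreducible curve and the general fibers have isomorphic visible
curves, then $\psi$ has degree zero on $B$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $B$ is a smooth curve and that the family is split. The bundle
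$\psi_i$ can be computed on the constituent containing $q_i$, with its gluing
sections regarded as marked points. By Keel's theorem its degree is nonnegative,
and is zero exactly when that constituent has constant moduli. Both statements
follow.
\end{proof}

The next lemma is a form of Krull's principal ideal theorem that survives a
contraction.

\begin{lem}\label{krull}
Let $h:W\to S$ be a surjective projective morphism of varieties and let $s\in S$.
Let $\mathcal E$ be a vector bundle of rank $r$ on $W$, with a filtration whose
quotients are line bundles that are nef on $h^{-1}(s)$. If the zero set $Z(\sigma)$
of a section $\sigma$ of $\mathcal E$ contains $h^{-1}(s)$, then
\[
\dim_s h(Z(\sigma))\geq\dim S-r .
\]
\end{lem}

\begin{proof}
Suppose that $r=1$ and that the inequality fails. After shrinking $S$, there is a
surface $S'\subseteq S$ meeting $h(Z(\sigma))$ exactly in $s$. Let $W'$ be a
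resolution of a surface in $W$ that maps onto $S'$. On $W'$, the section $\sigma$
cuts out a nonzero effective divisor $A$ supported over $s$. Since $W'\to S'$ is
proper and generically finite, $A^2<0$. But $A^2=\mathcal E\cdot A\geq0$, a
contradiction.

In general, apply this case to the image of $\sigma$ in the last quotient
$\mathcal E\to L$. Its zero set has a component $W_1$ with $s\in h(W_1)$ and
$\dim h(W_1)\geq\dim S-1$. On $W_1$, the section $\sigma$ lies in the kernel of
$\mathcal E\to L$, and we conclude by induction on $r$.
\end{proof}

We can now bound the codimension of the singular curves in a parameter space that
remembers only visible curves.

\begin{thm}\label{purity}
Let $\chr k>0$. Let $\cC\to T$ be a family of stable curves of genus $g$ with marked
points $q_1,\dots,q_m$ over a variety $T$. Assume the general fiber is smooth, and
let $\Delta\subset T$ be the locus of singular fibers. Let $c:T\to S$ be a surjective
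projective morphism whose fibers are connected and on whose fibers $\psi$ is
numerically trivial.

Let $t_0\in\Delta$ and $\delta=\delta(C_{t_0})$. If every visible component of
$C_{t_0}$ carries at least $4g+2\delta+3$ marked points, then
\[
\dim_{c(t_0)}c(\Delta)\geq\dim S-\delta .
\]
\end{thm}

\begin{proof}
Put $s=c(t_0)$. By Lemma \ref{visible}, all curves over $s$ have the same visible
curve $V$. Every component of $V$ has a special point, since $C_{t_0}$ is connected
and singular.

Suppose the inequality fails. Cutting $S$ by general hypersurfaces through $s$,
taking a component and shrinking, we obtain a variety of dimension $\delta+1$ that
meets $c(\Delta)$ exactly in $s$. Replace $S$ by this variety, and $T$ by a component
of its preimage that maps onto it. We no longer need the fibers of $c$ to be
connected. Thus $\dim S=\delta+1$, the curves over $s$ have visible curve $V$, and
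all other curves are smooth.

\step{Step 1: a linear system with bounded vanishing.}
Put $e=2g+\delta+1$. Select $e$ marked points on each component of $V$, and let $D$
be the sum of the corresponding sections of $\cC\to T$. Let $J$ index the other
marked points. There are more than $e$ of these on each component of $V$.

Evaluation at the points $q_j$, $j\in J$, gives an injection $H^0(V,D)\to k^J$. It
also gives an injection $H^0(C_t,D)\to k^J$ for every $t\in T$. For smooth $C_t$ this
holds because $|J|>\deg D$. For singular $C_t$, a section in the kernel vanishes on
$V$ and is constant on each remaining component, so it is zero by connectedness.

By Riemann--Roch, $h^0(V,D)=\deg D+\delta+1-g$, and every effective divisor $E$ of
degree $\delta+2$ on $V$ imposes independent conditions on $H^0(V,D)$. Only finitely
many such $E$ are supported on the special points. A general subspace
$\Lambda\subseteq H^0(V,D)$ of dimension $\delta+2$ meets $H^0(V,D-E)$ trivially for
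each of them. In other words,
\[
\sum_{a\ \mathrm{special}}\ord_a\varphi\leq\delta+1
\qquad\text{for all nonzero }\varphi\in\Lambda .
\]
Since every component of $V$ has a special point, this has two consequences.
\begin{enumerate}
\item[(i)] A nonzero $\varphi\in\Lambda$ has finitely many zeros. Counted with
multiplicity, at least $\deg D-\delta-1$ of them lie in $V^\circ$.
\item[(ii)] There are only finitely many points of $V$ at which some nonzero
$\varphi\in\Lambda$ vanishes to order at least $\delta+2$. Indeed, these points form
a closed set containing no special point.
\end{enumerate}

The codimension of $\Lambda$ is $\deg D-g-1$. Choose $\Lambda'\subseteq k^J$ of the
same codimension whose preimage in $H^0(V,D)$ is $\Lambda$, and let $\Lambda_t$ be its
preimage in $H^0(C_t,D)$. Riemann--Roch gives $\dim\Lambda_t\geq2$ for all $t$. For
$t$ over $s$, restriction to $V$ embeds $\Lambda_t$ in $\Lambda$.

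Let $P\to T$ be the projective $T$-scheme of pairs $(t,[\varphi])$ with
$0\neq\varphi\in\Lambda_t$. It is a closed subscheme of $\PP(\mathcal Q)$, where
$\mathcal Q$ is the coherent sheaf representing sections of $\cO(D)$
\cite[7.7.6]{EGA}. There is a tautological section $\varphi$ of
$\cO(D)\otimes\cO_P(1)$ on $\cC\times_TP$. The values $\varphi(q_j)$, $j\in J$, are
sections of $\cO_P(1)$ with no common zero. Hence $\cO_P(1)$ is globally generated.

\step{Step 2: contracting the total space.}
Regard a point $u\in C_t$ as one more marked point. This defines
$\cC\to\Mbar_{g,m+1}$. We keep defining visible components by $q_1,\dots,q_m$ alone.
By Keel's theorem, a multiple of $\psi_1+\dots+\psi_m$ gives a morphism from $\cC$ to
a projective space. Let $\cC\to S^+$ be the Stein factorization of its product with
$\cC\to S$. The class $\psi_1+\dots+\psi_m$ has degree $m$ on a smooth fiber $C_t$, so
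\[
\dim S^+\geq\delta+2 .
\]

Let $s^+\in S^+$ be the image of a node of a curve over $s$. When $u$ is this node,
the extra marked point is not on the visible curve. By Lemma \ref{visible}(1), every
point $(t,u)$ over $s^+$ therefore satisfies
\begin{equation}\label{hidden}
c(t)=s,\qquad u\in C_t\setminus V^\circ .
\end{equation}

\step{Step 3: imposing ramification.}
Since $\dim\Lambda_t\geq2$, the closed set of triples $(t,[\varphi],u)$ with
$\varphi(u)=0$ maps onto $\cC$. Let $W$ be a component that maps onto $\cC$, and let
$h:W\to S^+$ be the induced morphism.

Let $\pi:\cC^+\to W$ be the family of stable $(m+1)$-pointed curves. The last marked
point $u$ is a section in the smooth locus of $\pi$. Let $L$ be the pullback of
$\cO(D)\otimes\cO_P(1)$ to $\cC^+$. The jet of $\varphi$ along $u$ is a section
$\sigma$ of
\[
\mathcal E=\pi_*\bigl(L(-u)/L(-(\delta+2)u)\bigr).
\]
This bundle has rank $\delta+1$, and it has a filtration with quotients
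$u^*L\otimes\psi_{m+1}^{\otimes i}$ for $1\leq i\leq\delta+1$.

On $h^{-1}(s^+)$, the point $u$ avoids $D$ by \eqref{hidden}. So there
$u^*L\cong\cO_P(1)$, and all the quotients are nef. Moreover, at a point of
$h^{-1}(s^+)$, the bundle $L$ is trivial on the component of the fiber of $\pi$ that
contains $u$. Since $\varphi(u)=0$, the section $\varphi$ vanishes on this whole
component, and so $\sigma$ vanishes at that point. Lemma \ref{krull} now gives
\[
\dim_{s^+}h(Z(\sigma))\geq(\delta+2)-(\delta+1)=1 .
\]
Hence there are a smooth connected pointed curve $(B,0)$ and a map $B\to Z(\sigma)$
such that $B\to S^+$ is nonconstant and sends $0$ to $s^+$. Write
$(C_b,\varphi_b,u_b)$ for the triple at $b\in B$. By \eqref{hidden} we have
$u_0\notin V^\circ$. In particular, $u_b$ is none of the $q_i$ for general $b$.

\step{Step 4: the contradiction.}
Suppose $B\to S$ is nonconstant. Then $C_b$ is smooth for general $b$, and
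$\varphi_b$ has exactly $\deg D$ zeros. The zeros of $\varphi_0$ in $V^\circ$ are
isolated and lie at smooth points of $C_0$, so they persist in nearby fibers. By (i)
they account for at least $\deg D-\delta-1$ zeros of $\varphi_b$. There is also a zero
of order at least $\delta+2$ at $u_b$, and it is not among these because
$u_0\notin V^\circ$. This gives more than $\deg D$ zeros, which is impossible.

So $B$ maps to $s$, and we may take $B$ to be complete. For general $b$, the visible
curve of the $(m+1)$-pointed curve is either $V$, or $V$ with one more marked point
$u_b\in V^\circ$. In the second case $u_b$ has only finitely many possible positions,
by (ii). In both cases Lemma \ref{visible}(2) shows that $B\to S^+$ is constant. This
contradicts the choice of $B$.
\end{proof}

We now prove the main theorem.

\begin{thm}\label{break}
Let $X$ be a projective variety, let $x\in X$, and let $g\geq1$. If an irreducible
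family of nonconstant maps $f:(C,o)\to(X,x)$ from smooth pointed curves of genus $g$
has at least $2g-1$ moduli, then it specializes to a stable map having a rational
component whose image is a curve through $x$.
\end{thm}

\begin{proof}
Embed $X$ in a projective space, and let $d$ be the degree of the maps. Let $Z$ be a
projective variety that is finite over the closure of the family in the space of
stable maps and that carries a family. Put $N=\dim Z$. Let $R\subseteq X$ be the
union of the images of the noncontracted rational components of all members of $Z$.
We assume that $x\notin R$, and we prove that $N\leq2g-2$ by induction on $g$.

The set $R$ is constructible. It is stable under specialization, because a
noncontracted rational component specializes to a connected union of rational
components of the same total degree. Hence $R$ is closed. The same argument applies
to a model of $(X,x,Z)$ over a finitely generated ring. The condition $x\notin R$
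therefore survives reduction modulo a general maximal ideal, as do the other
hypotheses and the number $N$. So we may assume that $\chr k>0$.

We will use the following observation repeatedly.
\begin{itemize}
\item[$(*)$] If $A$ is a connected subcurve of a member and all components of $A$ are
rational, then $f(A)$ is a point or $f(A)\subseteq R$.
\end{itemize}
A \emph{tail} is a tree of smooth rational curves meeting the rest of the curve in
one node. By stability, a tail with at most one marked point is not contracted by
$f$. By $(*)$ it maps into $R$.

\step{Step 1: the case in which the genus never drops.}
Suppose every member of $Z$ has a component of geometric genus $g$. Each member is
then a smooth curve with tails attached, and $o$ is not on a tail because
$x\notin R$. Forgetting the map defines $Z\to M_{g,1}$.

This morphism is generically finite, by Mori's argument. Indeed, suppose that a
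complete curve $B$ in a fiber meets the locus of smooth domains. After a finite
cover of $B$, the maps define a rational map $C\times B\dashrightarrow X$ that is
regular near $\{o\}\times B$ and contracts this curve. By the rigidity lemma the maps
do not depend on $b\in B$, a contradiction. Diaz's bound now gives
$N\leq g-1\leq 2g-2$.

If $g=1$ we are always in this case, since a member with only rational components
would map into $R$. From now on we assume that some member $(C^0,o,f^0)$ has no
component of geometric genus $g$.

\step{Step 2: marking the components through $x$.}
Let $G$ be the connected component of $(f^0)^{-1}(x)$ containing $o$. It is either
the point $o$ or a union of contracted components. Put $M=\max(6g+1,2d+1)$. Mark $M$
general points on each noncontracted component of $C^0$ that meets $G$, and call these
points $q_1,\dots,q_m$.

Let $T\to Z$ be the $m$-fold iterated universal curve. It is a projective variety of
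dimension $N+m$ parametrizing stable maps $(C,o,q_1,\dots,q_m,f)$, and our choice is a
point $t_0\in T$. Forgetting $f$ and $o$ and stabilizing gives $T\to\Mbar_{g,m}$. Let
$\Delta\subset T$ be the preimage of the boundary. Then $t_0\in\Delta$.

Let $c:T\to S$ be the Stein factorization of the morphism defined by a multiple of
$\psi$, pulled back from $\Mbar_{g,m}$, together with the evaluations
$f(q_1),\dots,f(q_m)$. Two maps of degree at most $d$ from a smooth connected curve
to projective space coincide if they agree at $2d+1$ points. With Lemma
\ref{visible}(1), this shows that $c$ contracts no curve meeting the locus of smooth
domains. Hence
\[
\dim S=N+m .
\]

Let $T^\circ\subseteq T$ be the open set where $f(q_i)\notin R\cup\{x\}$ for all $i$. It
is a union of fibers of $c$, and it contains $t_0$. Over $T^\circ$, stabilization
collapses no component containing a point $q_i$. Otherwise $q_i$ would lie on a tail
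whose only other possible marked point is $o$. If $f$ contracted this tail, then it
would contain $o$ and $f(q_i)=x$. If not, then $f(q_i)\in R$ by $(*)$.

Thus, for $t\in T^\circ$, the visible curve $V$ of the stabilization is the
normalization of the union of those components of $C=C_t$ that contain some $q_i$. We
call these components of $C$ visible too. We call the preimages in $V$ of the nodes of
$C$ \emph{attaching points}. They are the special points, together with the points at
which tails without any $q_i$ are attached.

Let $U\subseteq C$ be the set of smooth points of $C$ on visible components. A
\emph{piece} is a connected component of $C\setminus U$. It is either a connected
subcurve, or a node both of whose branches are visible. A piece is a \emph{junction}
if $f$ maps it to a single point outside $R$. We say that $t\in T^\circ$ is
\emph{good} if
\begin{enumerate}
\item[(a)] each visible component is noncontracted and carries at least $M$ of the
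$q_i$, and
\item[(b)] the union of $U$ and the junctions is connected and contains $o$.
\end{enumerate}
The point $t_0$ is good. Indeed, either $G=\{o\}$ and there is one visible component,
or $G$ is a junction meeting all the visible components.

\step{Step 3: finding a large family of good degenerations.}
We first show that every point of the connected fiber $c^{-1}(c(t_0))$ is good. It
suffices to consider a smooth complete connected curve $B$ mapping to this fiber and
containing a good point. Split the family of stable maps over $B$, and consider a
constituent containing some $q_i$.

By Lemma \ref{visible}(1), after a finite cover of $B$ its general fibers are
identified with a fixed curve $V'$, on which the $q_i$ and the special points are
constant. At least $2d+1$ of the $q_i$ lie on $V'$, and their images in $X$ are
constant. So the map $f':V'\to X$ does not vary either. It is nonconstant, by (a) at
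the good point. The remaining sections of the constituent are $o$, if present, and
attaching points of tails. They lie in the finite set $(f')^{-1}(R\cup\{x\})$, so they
are constant as well. By uniqueness of stable limits, the constituent is a constant
family of pointed maps over all of $B$.

It follows that the pieces form flat families over $B$. Each has constant degree and
is attached to $V$ at a point with constant image in $X$. So whether a piece is a
junction does not depend on $b\in B$, and every point of $B$ is good.

Now let $\Sigma$ be an irreducible component of $c(\Delta)$ through $c(t_0)$, and let
$\Delta_0$ be a component of $\Delta$ mapping onto $\Sigma$. It meets $c^{-1}(c(t_0))$,
so it contains a good point $t_1$. Split the family over $\Delta_0$. We claim that a
general point $t\in\Delta_0$ is good.

Each visible component of $C_t$ specializes to a subcurve containing a visible
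component of $C_{t_1}$, which gives (a). Each piece of $C_t$ specializes into a piece
of $C_{t_1}$. If the latter is a junction, then so is the former, since it has degree
zero and $R$ is closed. Condition (b) at $t_1$ says that the visible vertices of the
dual graph, and the vertex carrying $o$, lie in a connected subgraph all of whose
edges and nonvisible vertices belong to junctions. The dual graph of $C_t$ is obtained
from that of $C_{t_1}$ by contracting edges, and the image of this subgraph has the
same property. This gives (b).

Let $V_1,\dots,V_l$ be the components of the visible curve at a general
$t\in\Delta_0$, and let $g_j$ be the genus of $V_j$. We have $g_j\geq1$, because
$f(V_j)$ is a curve not contained in $R$. We also have $g_j<g$. Otherwise $l=1$ and
the stabilization of $C_t$ would be smooth. Put
\begin{equation}\label{delta}
\delta=g-1+\chi(\cO_V)=g-1-\sum_{j=1}^l(g_j-1).
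\end{equation}
Then $\delta\leq g-1$, so $M\geq4g+2\delta+3$. Since $\Sigma$ is the only component of
$c(\Delta)$ through $c(t)$, Theorem \ref{purity} gives
\begin{equation}\label{lower}
N+m\leq\dim\Sigma+\delta .
\end{equation}

\step{Step 4: counting parameters.}
By Lemma \ref{visible}(2), $\dim\Sigma$ is at most the number of moduli of the data
\[
\bigl(V,\ f|_V,\ \text{attaching points},\ q_1,\dots,q_m\bigr)
\]
as $t$ varies in a dense open subset of $\Delta_0$. We bound this number.

For a piece $H$, let $r(H)$ be the number of its attaching points, and let $p_a(H)$ be
its arithmetic genus, taken to be zero for a node. Put
$\delta(H)=p_a(H)+r(H)-1\geq0$. Comparing Euler characteristics gives
\[
\delta=\sum_H\delta(H).
\]
There are three kinds of pieces.
\begin{enumerate}
\item $f(H)\subseteq R$. Given $f|_V$, there are finitely many choices for the
attaching points of $H$.
\item $H$ is a junction. Given $f|_V$ and the point $f(H)$, there are finitely many
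choices for the attaching points of $H$. Also $\delta(H)\geq1$, since otherwise $H$
would be a contracted tail with at most one marked point.
\item $f(H)$ is a curve not contained in $R$. By $(*)$, $H$ has a nonrational
component, so $r(H)\leq\delta(H)$.
\end{enumerate}

By (b), we can order the $V_j$ and choose points $a_j\in V_j$ as follows. The point
$a_1$ is $o$, or an attaching point of a junction containing $o$. For $j>1$, the point
$a_j$ is an attaching point of a junction that meets one of $V_1,\dots,V_{j-1}$. In all
cases $f(a_j)\notin R$.

For a fixed point $y\notin R$, the pointed maps $(V_j,a_j,f|_{V_j})$ with $f(a_j)=y$
have at most $2g_j-2$ moduli. Indeed, since $\Delta_0$ is complete, every stable limit
of such maps is the stabilization of a fiber of the corresponding constituent. Its
noncontracted rational components therefore map into $R$ and miss $y$. As
$1\leq g_j<g$, the induction hypothesis applies.

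Now specify the data in order, for $j=1,\dots,l$. At stage $j$ the point $f(a_j)$ is
already known, so $(V_j,a_j,f|_{V_j})$ costs at most $2g_j-2$ parameters. We then
specify the images of those junctions that meet $V_j$ and no earlier component. These
images lie on the curve $f(V_j)$, so each costs at most one parameter. After stage
$l$, the attaching points of pieces of the first two kinds are determined up to
finitely many choices. Those of a piece $H$ of the third kind cost at most $r(H)$
parameters, and the $q_i$ cost at most $m$. Each piece $H$ has thus cost at most
$\delta(H)$, and
\[
\dim\Sigma\leq\sum_{j=1}^l(2g_j-2)+\delta+m .
\]
Combining this with \eqref{lower} and \eqref{delta}, we obtain
\[
N\leq\sum_{j=1}^l(2g_j-2)+2\delta=2g-2 .\qedhere
\]
\end{proof}

\begin{remark}
The bound is sharp for every $g$ and in every characteristic. An elliptic curve $E$
has a separable cover $f:C\to E$ of genus $g$. For instance, take a chain of $g$ copies
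of $E$ mapping to $E$, and smooth each node using the local model $vw=t$,
$(v,w)\mapsto v+w$. The normal sheaf of $f$ is torsion of length $2g-2$. So $f$ is
unobstructed and moves with $2g-2$ moduli. All these maps pass through any given point
of $E$, and $E$ contains no rational curve.
\end{remark}

A first consequence concerns curves through general points. Over $\mathbb C$, for
varieties of nonnegative Kodaira dimension, \cite{CLM} proves the stronger inequality
with $g-1$ in place of $2g-2$.

\begin{cor}
Let $k$ be uncountable, and let $X$ be a projective variety of dimension $n\geq2$ that
is not uniruled. If a family of maps from smooth curves of genus $g$ has a member
through $r\geq2$ general points of $X$, then $(r-1)(n-1)\leq2g-2$.
\end{cor}

\begin{proof}
A very general point $x$ lies on no rational curve, so $g\geq 1$. The members through
$x$ pass through $r-1$ further general points. They therefore have at least
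$(r-1)(n-1)$ moduli, and Theorem \ref{break} applies.
\end{proof}

Next we recall the MRCC fibration \cite[IV.5.2]{Ko}. For a normal projective variety
$X$ over an uncountable field, it is a proper morphism $\rho:X^\circ\to Y^\circ$,
defined on a dense open subset of $X$, with rationally chain connected fibers and with
$\rho_*\cO_{X^\circ}=\cO_{Y^\circ}$. A rational curve in $X$ that meets a very general
fiber is contained in it. We let $Y$ be a projective model of $Y^\circ$.

\begin{thm}\label{mrcc}
Assume $k$ is uncountable. Let $X$ be a normal projective variety with MRCC fibration
$\rho:X\dashrightarrow Y$. If a covering family of nonconstant maps from smooth curves
of genus $g\geq2$ has variation $\nu\geq 2g-2+\dim Y$, then $\rho$ contracts its general
member. In particular, $X$ is uniruled if $\nu\geq 2g-2+\dim X$.
\end{thm}

\begin{proof}
Suppose the general member is not contracted. Let $\Gamma\subseteq X\times Y$ be the
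closure of the graph of $\rho$. Since $\rho$ is proper, the part of $\Gamma$ over
$Y^\circ$ is $X^\circ$. Lift the general members to $\Gamma$, mark a point $o$ on them,
and compose with the projection to $Y$. We get a family of nonconstant pointed maps to
$Y$ with at least $\nu+1$ moduli, whose evaluation at $o$ is dominant. The members
sending $o$ to a very general point $y$ have at least
\[
\nu+1-\dim Y\geq2g-1
\]
moduli.

By Theorem \ref{break}, some limit of these maps has a rational component whose image
is a curve through $y$. This limit is obtained from a limit stable map to $\Gamma$ by
composing and stabilizing. So the component comes from a rational curve in $\Gamma$.
Its image in $X$ is a rational curve that meets $\rho^{-1}(y)$ and is not contained in
it, a contradiction.

Finally, if $\rho$ contracts a covering family of curves, then its general fibers have
positive dimension, and $X$ is uniruled.
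\end{proof}

It remains to exclude fibers of dimension two. Lou does this with the Kodaira
dimension of $M_g$. We use adjunction instead, in the spirit of the classical work on
this question discussed in \cite{CC}. This works in any characteristic.

\begin{lem}\label{surface}
Let $C$ be a smooth curve of genus $g\geq2$ on a smooth projective surface $S$, with
$e=-K_S\cdot C>0$. Put
\[
\tau=\frac{C^2}{e}=1+\frac{2g-2}{e}.
\]
Then either $C$ has a plane model of degree at most $3\tau$, or there is a morphism
from $S$ onto a smooth curve $B$ whose restriction to $C$ is finite of degree at most
$2\tau$.
\end{lem}

\begin{proof}
The curve $C$ is nef, since $C^2>0$. For $0<t<1/\tau$ we have $(K_S+tC)\cdot C<0$, so
$K_S+tC$ is not pseudo-effective. Hence it is negative on some extremal ray, and this
ray is $K_S$-negative because $C$ is nef.

If the ray is spanned by a $(-1)$-curve, contract it by $\mu:S\to S'$. The image $C'$ of
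$C$ is nef. The divisor $K_{S'}+tC'$ is not pseudo-effective, because
$K_S+tC-\mu^*(K_{S'}+tC')$ is effective. Continuing in this way, we reach either
$\PP^2$, where the image of $C$ has degree less than $3/t$, or a $\PP^1$-bundle, where
it has degree less than $2/t$ on the fibers. The curve $C$ is not rational, so it is
never contracted and is not a fiber. Now take $t$ close to $1/\tau$.
\end{proof}

\begin{thm}\label{allcurves}
Assume $k$ is uncountable. Let $X$ be a projective variety of dimension $n\geq3$ into
which a very general curve of genus $g$ embeds.
\begin{enumerate}
\item If $n=3$ and $g\geq7$, then $X$ is rationally chain connected.
\item If $g\geq\max(n+1,10)$, then $X$ contains a rationally chain connected subvariety
of dimension at least $3$.
\end{enumerate}
In characteristic zero the word ``chain'' can be omitted.
\end{thm}

\begin{proof}
In both cases $g\geq n+1$. The Hilbert scheme of $X$ has countably many components. So
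there is an irreducible family of smooth curves in $X$ with variation $3g-3$. The
Brill--Noether theorem holds in every characteristic \cite{Os}. After shrinking the
family, we may therefore assume that no member has a $g^r_d$ with $(r+1)(g-d+r)>g$.

Let $X'$ be the normalization of the subvariety swept out by the family. In
characteristic zero, let $X'$ be a resolution of this subvariety instead. The general
member lifts to an embedded curve in $X'$. Let $\rho:X'\dashrightarrow Y$ be the MRCC
fibration. Since $\dim Y\leq n\leq g-1$, Theorem \ref{mrcc} shows that the general
member lies in a fiber of $\rho$.

It suffices to show that the general fiber has dimension at least $3$. Its image in $X$
is then the required subvariety. In characteristic zero this fiber is smooth, and hence
rationally connected \cite[IV.3.10]{Ko}.

Suppose the general fiber has dimension at most $2$. It contains an irreducible
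subfamily of variation at least $3g-3-\dim Y>0$, which must sweep out a surface. Hence
$\dim Y\leq n-2$. On a resolution $S$ of this surface, we obtain a family of smooth
curves with variation at least $3g-1-n\geq2g$. Its general member $C$ satisfies
$h^0(\cO_C(C))\geq3g-1-n>g$. So $\cO_C(C)$ is nonspecial, and
\[
C^2\geq4g-2-n,\qquad e=-K_S\cdot C\geq2g-n,\qquad \tau\leq1+\frac{2g-2}{2g-n}.
\]

Apply Lemma \ref{surface}. If it gives a morphism $S\to B$, then the curves of the
family cover $B$ with variation at least $2g$. Theorem \ref{mrcc}, applied to $B$, shows
that $B\cong\PP^1$. In either case, then, $C$ has a $g^1_d$ with $d\leq2\tau$ or a
$g^2_d$ with $d\leq3\tau$.

In case (1) we have $\tau\leq2+\frac1{11}$, so $C$ has a $g^1_4$ or a $g^2_6$. This is
excluded for $g\geq7$. In case (2) we have $\tau<3$, so $C$ has a $g^1_5$ or a $g^2_8$.
This is excluded for $g\geq10$.
\end{proof}

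\begin{remark}
A general complex curve of genus $6$ lies on the quintic del Pezzo surface \cite{AH}.
The product of this surface with an elliptic curve is not rationally chain connected.
So part (1) fails for $g=6$.
\end{remark}

We finish with the example. The parametrization in its proof is the threefold version
of Shioda's parametrization of the Fermat surface of degree $p+1$ \cite{Sh}.

\begin{thm}\label{example}
If $\chr k=p\geq5$, there is a smooth projective threefold of general type into which
every smooth projective curve embeds.
\end{thm}

\begin{proof}
The hypersurface $X_0\subset\PP^4$ given by
\[
x_0^px_1+x_0x_1^p+x_2^px_3+x_2x_3^p+x_4^{p+1}=0
\]
is smooth, and its canonical bundle $\cO(p-4)$ is ample. Let $K$ be its function field.
Set $x_0=1$, and let $K'=K(t)$ with $t^p=x_2$. With $s=x_1+tx_3$, the equation becomes
\[
s+s^p+(t^{p^2}-t)x_3+x_4^{p+1}=0 .
\]
Thus $K'=k(s,t,x_4)$ is the function field of $\PP^3$. Since $X_0$ is not rational,
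$K'/K$ is purely inseparable of degree $p$.

By the correspondence between inseparable morphisms and foliations \cite{Ek}, the
subfield $K$ defines a saturated rank one subsheaf $\cF\subset T_{\PP^3}$. The quotient
$\pi:\PP^3\to X_1$ by $\cF$ is a homeomorphism onto a normal projective variety with
function field $K$. Let $U\subseteq\PP^3$ be the open set on which $\cF$ is a subbundle.
Its complement has codimension at least $2$. The variety $\pi(U)$ is smooth, and
$\ker d\pi=\cF$ on $U$. By \cite{CP}, there is a projective resolution $X\to X_1$ that
is an isomorphism over $\pi(U)$. The threefold $X$ is birational to $X_0$, so it is of
general type.

Let $C$ be a smooth projective curve, and embed it in $\PP^3$. The group
$\mathrm{PGL}_4$ acts transitively on $\PP^3$ and on the five-dimensional variety of
tangent directions. In the latter, the tangent directions of $C$ form a curve and the
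directions of $\cF|_U$ form a threefold. By a dimension count, a general translate of
$C$ lies in $U$ and is nowhere tangent to $\cF$. On this translate $\pi$ is injective
and unramified. It therefore embeds $C$ in $\pi(U)\subseteq X$.
\end{proof}

\begin{thebibliography}{EHKV}

\bibitem[AO]{AO} D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz schemes in
mixed characteristics}, Contemp. Math. \textbf{276} (2001), 89--100.

\bibitem[AH]{AH} E.~Arbarello and J.~Harris, \emph{Canonical curves and quadrics of
rank 4}, Compositio Math. \textbf{43} (1981), 145--179.

\bibitem[CC]{CC} A.~Castorena and C.~Ciliberto, \emph{On a theorem of Castelnuovo and
applications to moduli}, Kyoto J. Math. \textbf{51} (2011), 633--645.

\bibitem[CLM]{CLM} N.~Chen, R.~Lazarsfeld and F.~Moretti, \emph{Connecting families of
curves}, arXiv:2609.20716.

\bibitem[CP]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of
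threefolds in positive characteristic I, II}, J. Algebra \textbf{320} (2008),
1051--1082, and \textbf{321} (2009), 1836--1976.

\bibitem[Di]{Di} S.~Diaz, \emph{A bound on the dimensions of complete subvarieties of
$\mathcal M_g$}, Duke Math. J. \textbf{51} (1984), 405--408.

\bibitem[EHKV]{EHKV} D.~Edidin, B.~Hassett, A.~Kresch and A.~Vistoli, \emph{Brauer
groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.

\bibitem[Ek]{Ek} T.~Ekedahl, \emph{Foliations and inseparable morphisms}, Proc. Sympos.
Pure Math. \textbf{46}, Part 2 (1987), 139--149.

\bibitem[Go]{Go} F.~Gounelas, \emph{Free curves on varieties}, Doc. Math. \textbf{21}
(2016), 287--308.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique
III, seconde partie}, Publ. Math. IH\'ES \textbf{17} (1963).

\bibitem[JLR25]{JLR25} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Optimal bounds in
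Bend-and-Break}, arXiv:2509.08065.

\bibitem[JLR26]{JLR26} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Finding large
families of rational curves through Bend-and-Break}, arXiv:2608.27696.

\bibitem[Ke]{Ke} S.~Keel, \emph{Basepoint freeness for nef and big line bundles in
positive characteristic}, Ann. of Math. \textbf{149} (1999), 253--286.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer,
1996.

\bibitem[Loo]{Loo} E.~Looijenga, \emph{On the tautological ring of $\mathcal M_g$},
Invent. Math. \textbf{121} (1995), 411--419.

\bibitem[Lou]{Lou} S.~Lou, \emph{Threefolds containing all curves are rationally
connected}, arXiv preprint, October 2024.

\bibitem[Mo]{Mo} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann.
of Math. \textbf{110} (1979), 593--606.

\bibitem[Os]{Os} B.~Osserman, \emph{A simple characteristic-free proof of the
Brill--Noether theorem}, Bull. Braz. Math. Soc. \textbf{45} (2014), 807--818.

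\bibitem[Sa]{Sa} G.~K.~Sankaran, \emph{Smooth rationally connected threefolds contain
all smooth curves}, arXiv:0710.3290.

\bibitem[Sh]{Sh} T.~Shioda, \emph{An example of unirational surfaces in characteristic
$p$}, Math. Ann. \textbf{211} (1974), 233--236.

\end{thebibliography}

\end{document}
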